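\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\sa}{\mathsf a}
\newcommand{\sB}{\mathsf b}
\newcommand{\sC}{\mathsf c}
\newcommand{\sW}{\mathsf W}
\newcommand{\zin}{\zeta^{\mathrm{in}}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title[Saturation at the transition to instability]{Nonlinear saturation at the transition to instability for inviscid shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the nonlinear dynamics of the two dimensional Euler equations near a monotonic shear flow that has just become unstable, with small growth rate $\sigma$. We prove the trapping scaling predicted in the physics literature: an arbitrarily small generic perturbation grows to size $\sigma^2$ and stops there. For odd profiles the upper bound holds for all times, with an explicit universal constant. Without symmetry it holds for a time of order $\sigma^{-2}$ after saturation. As $\sigma\to0$, the nonlinear stage converges to a unique solution of the nonlinear critical layer equation, and this solution does not decay. For odd profiles we also show that an open set of perturbations never relaxes to a shear flow, and that stability passes to steady cat's eyes of amplitude $\sigma^2$.
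\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega=\mathbb T_{2\pi}\times(-1,1)$, and let $(u,v)$ solve the incompressible Euler equations in $\Omega$ with $v=0$ on the walls. Given a shear flow $(U(y),0)$, we may assume after a Galilean change of frame that the two flows have the same flux. Then $(u,v)=(U-\psi_y,\psi_x)$, and the vorticity, taken with the sign $w=\partial_yu-\partial_xv=U'+\omega$, satisfies
\begin{equation}\label{euler}
\partial_tw+(U-\psi_y)\partial_xw+\psi_x\partial_yw=0,\qquad-\Delta\psi=\omega,\qquad\psi|_{y=\pm1}=0.
\end{equation}
We study the profiles considered by Sinambela and Zhao \cite{SZ}:
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item $U\in C^4[-1,1]$, $U'>0$ and $U(0)=U''(0)=0$;
\item $K:=-U''/U>0$ on $[-1,1]$.
\end{enumerate}
Note that $K\in C^1$. Denote by $-1-\delta$ the lowest Dirichlet eigenvalue of $\mathcal H=-\partial_y^2-K$, and by $\chi>0$ its eigenfunction, normalized in $L^2(-1,1)$. The flow is linearly unstable when $\delta>0$ \cite{Lin03}. We call it \emph{critical} when $\delta=0$.

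The linear transition is well understood. For a family $U_{m,\gamma}$ obtained by adding a thin bump of vorticity to a stable flow, it is shown in \cite{SZ} that an eigenvalue leaves the continuous spectrum at a threshold $m_*$, with growth rate $\sigma\approx\gamma(m-m_*)$. Steady non-shear flows near the threshold are also constructed there, following Lin and Zeng \cite{LZ}. On the stable side there is linear inviscid damping \cite{WZZ} and, under support conditions, nonlinear damping of Gevrey perturbations \cite{IJ,MZ}. On the unstable side, some solutions leave a neighborhood of the shear flow \cite{Gre,BGS,Lin04}. These results do not say how far the solutions go, or what they do afterwards.

A dissipative bifurcation typically saturates at amplitude $\sigma^{1/2}$. For an eigenvalue born in the continuous spectrum, this law was proposed in \cite{SR}. The accepted prediction is instead the \emph{trapping scaling} $\sigma^2$: growth should stop once particles trapped by the wave oscillate at a frequency comparable to $\sigma$. It comes from plasma physics \cite{OWM,Cra}. For shear flows it comes from the formal theory of nonlinear critical layers \cite{CS,GL}; see the review \cite{BMT}. We know of no earlier proof for the Euler equations. The closest rigorous tool is Shepherd's comparison with a nearby stable flow \cite{She}, which leads here to a bound of order $\sigma^{1/2}$.

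\subsection{Main results}
Fix a critical profile $U_*$ and a number $\Lambda>\max U_*'$. Throughout, $U$ satisfies (A1) and (A2) and lies in a small $C^4$ neighborhood of $U_*$. Solutions are Yudovich solutions with $|w|\le\Lambda$.

\begin{theorem}[Saturation]\label{T1}
Let $\eta=\|\omega(0)\|_{L^2}$ be small and put $\mu=\delta_+^2+\eta^{4/5}$. Then
\[
\|\omega(t)\|_{L^2}+\|v(t)\|_{L^\infty}\le C\mu
\]
for $|t|\le(C\mu)^{-1}$. If $U$ is odd, this holds for all $t\in\mathbb R$. When $\delta=0$, the exponent $4/5$ cannot be increased.
\end{theorem}

Write $f_k(y)=\frac1{2\pi}\int fe^{-ikx}dx$. The amplitude of the critical wave and the oscillation frequency of the particles it traps are
\[
a=\int_{-1}^1\psi_1\chi\,dy,\qquad\varpi=\big(2U'(0)\chi(0)|a|\big)^{1/2}.
\]
For $\delta>0$, Lemma \ref{mode} gives a solution $(c,\phi)$ of the Rayleigh equation with $\sigma:=\IM c\approx\delta$. Moreover $c/\sigma\to\sC=\nu+i$ as $U\to U_*$, where $\nu\in\mathbb R$ depends only on $U_*$ and vanishes if $U_*$ is odd. The unstable component of a perturbation is $b_+[\omega]=\int\omega_1\phi\,(U-c)^{-1}dy$.

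The nonlinear critical layer equation, or single wave model, is the following system on $\mathbb T_{2\pi}\times\mathbb R$:
\begin{equation}\label{model}
\begin{gathered}
\partial_\tau\sW+Y\partial_x\sW+\Phi_x\partial_Y\sW=0,\qquad\sW=-\tfrac12Y^2+\Phi+Z,\\
\Phi=2\RE(\sa(\tau)e^{ix}),\qquad\mathrm{p.v.}\!\int Z_1\,dY=\pi\big(i\nu\dot\sa-(1+\nu^2)\sa\big).
\end{gathered}
\end{equation}
The principal value is made precise in Section \ref{univ}.

\begin{theorem}[Trapping scaling and universality]\label{T2}
Let $\delta>0$, and let $g\in L^\infty(\Omega)$ satisfy $b_+[g]\ne0$. For $0<\eta\le\eta_*(U,g)$ there are $x_\eta\in\mathbb T_{2\pi}$ and $t_\eta=\sigma^{-1}\log(1/\eta)+O_{U,g}(1)$ such that the solution with $\omega(0)=\eta g$ has the following properties.
\begin{enumerate}[(a)]
\item \textup{(Amplitude)} With $T=t_\eta+(C\sigma^2)^{-1}$, or $T=\infty$ if $U$ is odd,
\[
C^{-1}\sigma^2\le\sup_{0\le t<T}\|v(t)\|_{L^2}\le C\sigma^2 .
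\]
The constant $C$ does not depend on $\eta$, $g$ or $\sigma$.
\item \textup{(Universality)} System \eqref{model} has exactly one solution on $\tau\in\mathbb R$ with $\sa$ continuous, $|\sa|+\|Z\|_{L^2}=O(e^\tau)$, and $e^{i\sC\tau}\sa\to1$ as $\tau\to-\infty$. Let $U\to U_*$, with any admissible choice of $g$ and $\eta$, and put $t=t_\eta+\tau/\sigma$. Then
\[
\frac{U'(0)\chi(0)}{\sigma^2}e^{ix_\eta}a(t)\to\sa(\tau),\qquad
\frac{U'(0)}{K(0)\sigma^2}\Big[w\Big(t,x+x_\eta,\frac{\sigma Y}{U'(0)}\Big)-U'(0)\Big]\rightharpoonup\sW .
\]
The first limit is locally uniform in $\tau$. The second is weak in $L^2_{\rm loc}$ for each $\tau$.
\item \textup{(Persistence)} The limit satisfies $0<\limsup_{\tau\to\infty}|\sa(\tau)|<\infty$.
\end{enumerate}
\end{theorem}

Let $\mathsf p(m)$, $m>0$, be the decreasing rearrangement of $\cos x-Y^2/2$ on $\mathbb T_{2\pi}\times\mathbb R$, and set
\[
\Theta=\int_0^\infty\Big(\mathsf p(m)+\frac{m^2}{32\pi^2}\Big)^2dm .
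\]

\begin{theorem}[Odd profiles]\label{T3}
Let $U$ be odd and $\delta>0$. Below, $o(1)\to0$ as $U\to U_*$.
\begin{enumerate}[(a)]
\item \textup{(Universal constant)} If $\|\omega(0)\|_{L^2}\le\sigma^3$, then
\[
\sup_{t\in\mathbb R}\varpi(t)\le\big(\pi^2/\Theta+o(1)\big)\sigma .
\]
\item \textup{(No relaxation)} There is an $L^2$-open set of data for which
\[
\inf_{t\in\mathbb R}\|v(t)\|_{L^2}>0,\qquad C^{-1}\sigma^2\le\limsup_{t\to\infty}\|v(t)\|_{L^2}\le C\sigma^2 .
\]
For every $g$ in a nonempty open subset of $L^\infty$, it contains $\omega(0)=\eta g$ for all small $\eta>0$.
\item \textup{(Exchange of stability)} There is a nonempty set $\mathcal M$ of steady solutions whose vorticities are rearrangements of $U'$ and which satisfy
\[
\varpi=\Big(\frac{4\pi^2}{5\Theta}+o(1)\Big)\sigma .
\]
The set $\mathcal M$ is Lyapunov stable in the $L^2$ norm of the vorticity.
\end{enumerate}
\end{theorem}

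\begin{remark}
We comment on the scope of these results.
\begin{enumerate}[(i)]
\item For fixed small $\gamma$, the theorems apply to the flows $U_{m,\gamma}$ of \cite{SZ} with $m$ near $m_*$. The instability found there saturates at size $(m-m_*)^2$. We do not track the dependence of the constants on $\gamma$.
\item Numerical quadrature gives $\Theta\approx2.7$. The constants in Theorem \ref{T3} are therefore about $3.6$ and $2.9$, whatever the profile.
\item Conservation laws have been used to rule out convergence to a shear flow in \cite{DD} and, in the infinite channel, in \cite{GuL}. The lower bound on the $\limsup$ in Theorem \ref{T3}(b) is of a different kind, since it does not deteriorate as $\eta\to0$.
\item We do not know whether the bound for all times survives when $U$ is not odd. In that case the vorticity is not a single function of the stream function. The assumption (A2) is used throughout.
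\end{enumerate}
\end{remark}

\subsection{Notations and conventions}
Constants in $C$, $\lesssim$ and $\approx$ depend only on $U_*$ and $\Lambda$ unless a subscript says otherwise. The norm $\|\cdot\|$ is that of $L^2$, and $f^*$ is the decreasing rearrangement of $f$. We put
\[
\Psi(y)=-\int_0^yU,\qquad w_m=U'(0)=\max U',\qquad\A=-\Delta-K .
\]
We decompose the perturbation by
\[
\zeta=\omega-K\psi=\A\psi,\qquad\psi^\parallel=2\RE(ae^{ix})\chi,\qquad\psi^\perp=\psi-\psi^\parallel,
\]
so that $\A\psi^\parallel=-\delta\psi^\parallel$. Its size is measured by
\[
N=|a|+\|\zeta\|,\qquad\N=|a|^{5/2}+\|\zeta\|^2 .
\]

\subsection{Idea of the proofs}
Arnold's energy--Casimir functional \cite{Arn} behaves like $\|\zeta\|^2-\delta|a|^2$, so it stops controlling the wave at the threshold. We add the fact that $w$ cannot exceed its initial maximum. The linear wave $U'+K\psi^\parallel$ overshoots that maximum by about $|a|$ on a set of area about $|a|^{1/2}$, and $\zeta$ must cancel the overshoot. Hence $\|\zeta\|^2\gtrsim|a|^{5/2}$. Comparing $|a|^{5/2}$ with $\delta|a|^2$ gives $|a|\lesssim\delta^2$. Using the full distribution of $w$ gives the sharp coefficient. Non-analytic terms of this type were derived formally for mean field models in \cite{OY}.

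The same functional controls the nonlinear term in the equation for the unstable mode exactly up to amplitude $\sigma^2$, without any derivative of the vorticity. This yields the lower bounds, and the compactness needed for \eqref{model}. The proof of persistence adapts E.~Hopf's argument on flows without conjugate points, in the form used in \cite{BP}. The construction of $\mathcal M$ follows Burton's variational method \cite{Bur}.

\section{Preliminary}

\subsection{Plan of the article}
This section contains the estimates on the energy--Casimir functional and on the two hyperbolic modes. The three theorems are proved in Section \ref{proofs}. Appendix \ref{appA} constructs the unstable mode and Appendix \ref{appB} constructs the Casimir.

\subsection{Estimates}

\begin{lemma}\label{spec}
We have $\|\psi^\perp\|_{H^2}\lesssim\|\zeta\|$, $\|\omega\|\approx N$ and $\|v\|_{L^\infty}\lesssim\N^{2/5}$. Moreover,
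\begin{equation}\label{quad}
\langle\A\psi,\psi\rangle\ge-4\pi\delta|a|^2+\langle\A\psi_0,\psi_0\rangle .
\end{equation}
For a suitable $C_0$, define on functions $f=f(y)$ the quadratic form
\[
Q(f)=\tfrac12\langle\A^{-1}f,f\rangle+C_0\Big(\int_\Omega f+K\A^{-1}f\Big)^2 .
\]
It is bounded on $L^1$, and $\int_\Omega f^2/2K+Q(f)\gtrsim\|f\|^2$.
\end{lemma}

\begin{proof}
The function $U$ solves $\mathcal HU=0$ and has exactly one zero in $[-1,1]$. By Sturm's theorem, the second Dirichlet eigenvalue of $\mathcal H$ is positive. On the $k$th Fourier mode, $\A$ acts as $\mathcal H+k^2$. This gives \eqref{quad} and the first two bounds. Since $\zeta$ is bounded, $\|\zeta\|_{L^{5/2}}\lesssim\|\zeta\|^{4/5}$, and the $W^{2,5/2}$ estimate gives the third.

In one dimension $\A^{-1}$ maps $L^1$ to $L^\infty$, so $Q$ is bounded on $L^1$. Let $p=\A^{-1}f$ and $r=f+Kp=-p''$. Then $\int f^2/K+fp=\int r^2/K-p'^2$. Suppose first that $\int r=0$. Then $q=\int_{-1}^yr$ vanishes at $\pm1$, and $-p'$ is $q$ minus its mean. Since $(U''/K)'=-U'$,
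\[
\int\frac{r^2}K-p'^2\ge\int\frac{q'^2}K-q^2=\int\frac{U'^2}K\Big|\Big(\frac q{U'}\Big)'\Big|^2\gtrsim\|r\|^2\gtrsim\|f\|^2 .
\]
In general, subtract the mean of $r$ and take $C_0$ large.
\end{proof}

Let $h(y,s)$ be the function of Lemma \ref{casimir}, and define
\[
B(y,z)=\int_0^z\big(h(y,U'+s)-\Psi\big)ds,\qquad
\F=\int_\Omega B(y,\omega)-\frac12\|\nabla\psi\|^2+C_0\Big(\int_\Omega\omega\Big)^2 .
\]

\begin{lemma}\label{cons}
If $U$ is odd, $\F$ is conserved. In general, $|\frac d{dt}\F|\lesssim\N^{7/5}$.
\end{lemma}

\begin{proof}
Both $\int\omega$ and the energy $E=\int\Psi\omega+\frac12\|\nabla\psi\|^2$ are conserved. Since $w$ is transported and $v$ has zero mean in $x$,
\[
\frac{d\F}{dt}=\int_\Omega v\int_{U'}^w\partial_yh(y,s)\,ds .
\]
This vanishes for odd $U$. In general, by Lemma \ref{casimir}(iii), the inner integral is $O(\omega^2)$ and is supported where $|\omega|\gtrsim y^2$. Write $\omega=K\psi^\parallel+(\zeta+K\psi^\perp)$. On that support, and outside a strip $|y|\lesssim|a|^{1/2}$, the second term dominates. Inside the strip, the first term contributes $O(|a|^{5/2})$ to $\int\omega^2$. Hence $|\frac d{dt}\F|\lesssim\|v\|_{L^\infty}\N$.
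\end{proof}

\begin{lemma}\label{expand}
For small $\ell>0$, let $\zin$ be the restriction of $\zeta$ to the set $\{|y|\le\ell,\ |\zeta|\le\ell^2\}$. If $N\le N_\ell$, then
\begin{equation}\label{sharp}
\F\ge\frac{\|\zin\|^2}{2K(0)}+\frac{\|\zeta-\zin\|^2}C-C\sqrt\ell\,\|\zeta\|^2-2\pi\delta|a|^2-C_\ell|a|^{11/4}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{casimir}(ii), the function $\beta(z)=B(y,z)-z^2/2K$ vanishes to first order at $0$, and $|\beta''|\lesssim\min(|z|^{1/2},|z|/|y|)$. Therefore
\[
|\beta(p+z)-\beta(z)|\lesssim|p|^{11/4}|y|^{-1/2}+|p||z|^{3/2}.
\]
For bounded functions $p$ and $z$ this gives
\begin{equation}\label{taylor}
\int B(y,Kp+z)=\int B(y,z)+\tfrac12Kp^2+pz+O\big(\|p\|_\infty^{11/4}+\|p\|_\infty\|z\|^{3/2}\big).
\end{equation}
Take $p=\psi$ and $z=\zeta$. Using $\|\psi\|_\infty\lesssim N$, Young's inequality and \eqref{quad}, we obtain
\[
\F\ge\int B(y,\zeta)+Q(\zeta_0)-2\pi\delta|a|^2-\sqrt\ell\,\|\zeta\|^2-C_\ell|a|^{11/4}.
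\]
Split $\zeta=\zin+\zeta^{\rm out}+\zeta^{\rm big}$, where $\zeta^{\rm big}=\zeta\mathbf 1_{|\zeta|>\ell^2}$. We have $B(y,z)\gtrsim z^2$ always, and $B(y,z)\ge(1-C\ell)z^2/2K$ when $|z|\le\ell^2$. Also
\[
\|\zin\|_{L^1}+\|\zeta^{\rm big}\|_{L^1}\lesssim\sqrt\ell\,\|\zeta\|+\ell^{-2}\|\zeta\|^2\lesssim\sqrt\ell\,\|\zeta\| .
\]
So $Q(\zeta_0)=Q(\zeta_0^{\rm out})+O(\sqrt\ell\,\|\zeta\|^2)$. Apply the last assertion of Lemma \ref{spec} to $\zeta_0^{\rm out}$.
\end{proof}

Fixing $\ell$, we find $N_0>0$ such that
\begin{equation}\label{coer}
C^{-1}\|\zeta\|^2\le\F+2\pi\delta|a|^2+C|a|^{11/4}\qquad\text{whenever }N\le N_0 .
\end{equation}
The next lemma is the source of the trapping scaling.

\begin{lemma}\label{trap}
After decreasing $N_0$, the condition $N\le N_0$ implies
\[
\N\lesssim\F_++\|(w-w_m)_+\|^2+\delta_+^5 .
\]
\end{lemma}

\begin{proof}
We have $U'\ge w_m-Cy^2$. Thus $U'+K\psi^\parallel\ge w_m+|a|/C$ on the set where $\RE(ae^{ix})\ge|a|/2$ and $|y|\le|a|^{1/2}/C$. This set has area $\approx|a|^{1/2}$. Since $w-U'-K\psi^\parallel=\zeta+K\psi^\perp$,
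\[
|a|^{5/4}\lesssim\|(w-w_m)_+\|+\|\zeta\| .
\]
With \eqref{coer}, this gives $\N\lesssim\F_++\|(w-w_m)_+\|^2+\delta_+|a|^2+|a|^{11/4}$. Absorb the last term, and use Young's inequality on the previous one.
\end{proof}

We turn to the dynamics of the critical mode. With $u'=(-\psi_y,\psi_x)$, equation \eqref{euler} reads $\omega_t+U\zeta_x=-u'\cdot\nabla\omega$. Let $\phi\in H^2\cap H_0^1$ have norm $O(1)$, and let $|c|\approx|\IM c|=\epsilon$ be small. Put $\theta=\phi/(U-c)$ and $b=\int\omega_1\theta\,dy$. Writing $U\theta=\phi+c\theta$, we get
\begin{equation}\label{bdot}
\dot b+icb=-i\int\psi_1\big((\mathcal H+1)\phi-cK\theta\big)dy+\mathcal R,
\end{equation}
where $\mathcal R=\frac1{2\pi}\int_\Omega\omega\,u'\cdot\nabla(\theta e^{-ix})$. We have
\begin{equation}\label{rem}
|\mathcal R|\lesssim\epsilon^{-3/2}N\|\zeta\|+|\log\epsilon|\,N^2 .
\end{equation}
Indeed, for the part $\zeta$ of $\omega$, use $\|\theta\|_{H^1}\lesssim\epsilon^{-3/2}$ and $\sup_y\|u'(\cdot,y)\|_{L^2_x}\lesssim N$. For the part $K\psi$, integrate by parts and use $u'\cdot\nabla(K\psi)=K'\psi v$ and $\|\theta\|_{L^1}\lesssim|\log\epsilon|$.

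Now let $\delta>0$ and take $(c,\phi)$ and $I$ from Lemma \ref{mode}. We attach the subscript $+$ to $c,\theta,I$ and the subscript $-$ to their complex conjugates. Put
\[
b_\pm=\int\omega_1\theta_\pm\,dy,\qquad|b|^2=|b_+|^2+|b_-|^2,\qquad R=|a|+\sigma^{-1/2}\|\zeta\| .
\]

\begin{lemma}\label{hyp}
If $R\le\sigma^2$, then
\begin{gather}
|\dot b_\pm+ic_\pm b_\pm|\lesssim R^2/\sigma,\qquad|\dot\F|\lesssim(\sigma R^2)^{7/5},\qquad|b|\lesssim R,\label{h1}\\
R^2\lesssim|a|^2+\F_+/\sigma,\qquad R^2\lesssim|b|^2+\F_+/\sigma .\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
The integral in \eqref{bdot} vanishes for these modes. So the first two bounds follow from \eqref{rem} and Lemma \ref{cons}. The first bound in \eqref{h2} is \eqref{coer}.

Let $o(1)$ refer to $U\to U_*$ with $\ell$ fixed. By \eqref{plemelj} and $\|\psi_1^\perp\|_{C^1}\lesssim\|\zeta\|$,
\begin{equation}\label{brep}
b_\pm=I_\pm a+\int\zeta_1\theta_\pm\,dy+o(R).
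\end{equation}
Rescaling $y$ by $\sigma$ shows that
\[
K(0)\|\theta_\pm\|^2=(1+o(1))\frac{\IM I}\sigma=(1+o(1))\frac{|I|^2}\delta,\qquad\int\theta_+\overline{\theta_-}\,dy=o(\sigma^{-1}).
\]
In particular $|b|\lesssim R$. The contributions of $\zeta^{\rm out}$ and $\zeta^{\rm big}$ to \eqref{brep} are $O_\ell(\|\zeta\|)$ and $O_\ell(\|\zeta\|^2/\sigma)$, hence $o(R)$. Since $\|\zin\|^2\ge4\pi\|\zin_1\|^2_{L^2(-1,1)}$, Bessel's inequality and \eqref{sharp} give
\[
\frac{\F}{2\pi\delta}\ge\sum_\pm\Big|\frac{b_\pm}{I_\pm}-a\Big|^2-|a|^2-\big(C\sqrt\ell+o(1)\big)R^2 .
\]
The first two terms on the right add up to at least $\frac12|a|^2-C|b|^2$. Combine this with the first bound in \eqref{h2} and take $\ell$ small.
\end{proof}

\section{Proofs}\label{proofs}

\subsection{Saturation}

\begin{proof}[Proof of Theorem \ref{T1}]
The quantity $\|(w-w_m)_+\|$ is conserved, and $N$ is continuous in time. Suppose that at some time $t_0$ we have $N\le N_0$ and
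\[
\F_++\|(w-w_m)_+\|^2+\delta_+^5\le D,
\]
with $D$ small. While $N\le N_0$ and $\F\le2D$, Lemma \ref{trap} gives $\N\lesssim D$, so that $N\le N_0/2$. Lemma \ref{cons} then gives $|\dot\F|\lesssim D^{7/5}$. By continuity,
\begin{equation}\label{upper}
\N\lesssim D\quad\text{for }|t-t_0|\le C^{-1}D^{-2/5},\text{ and for all $t$ if $U$ is odd.}
\end{equation}
At $t_0=0$ we may take $D\approx\eta^2+\delta_+^5$. Lemma \ref{spec} gives the stated bound.

For optimality, let $\delta=0$. In \eqref{bdot} take $\phi=\chi$ and $c=i\epsilon$, and choose $\omega(0)=2\epsilon^3\RE(\bar\theta e^{ix})$. Then $\eta\approx\epsilon^{5/2}$ and $b(0)\approx\epsilon^2$. For $t\le(C\epsilon^2)^{-1}$, estimate \eqref{upper} gives $\N\lesssim\epsilon^5$. Together with \eqref{plemelj}, \eqref{bdot} and \eqref{rem}, this yields
\[
|b|\lesssim\epsilon^2,\qquad|\dot b-\epsilon b|\lesssim\epsilon\big(|a|+\epsilon^{5/2}\big).
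\]
Suppose that $|a|\le\kappa\epsilon^2$ on $[0,M/\epsilon]$ with $\kappa$ small. Then $|b|\gtrsim\epsilon^2e^{\epsilon t}$ on this interval, which is impossible for a large constant $M$. So at some time $\|v\|\gtrsim|a|\gtrsim\eta^{4/5}$.
\end{proof}

\subsection{Trapping scaling and universality}\label{univ}

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Put $\rho(t)=|b_+(0)|e^{\sigma t}$. We claim that, as long as $\rho\le\kappa_0\sigma^2$,
\begin{equation}\label{boot}
R\le C_1\rho+C_2\eta .
\end{equation}
Here $\kappa_0$ is small, $C_1$ is large, and only $C_2$ depends on $(U,g)$. Assume \eqref{boot} up to time $t$. Integrating \eqref{h1} gives
\begin{align*}
|b_+(t)-b_+(0)e^{-ict}|&\lesssim\sigma^{-2}\big(C_1^2\rho^2+C_2^2\eta^2e^{\sigma t}\big),\\
|b_-(t)|&\lesssim|b_-(0)|+\sigma^{-2}\big(C_1^2\rho^2+C_2^2\eta^2\big),\\
|\F(t)|&\lesssim|\F(0)|+C_1^3\sigma^2\rho^2+(C_2\eta)^{14/5}t .
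\end{align*}
As $\eta\to0$ with $(U,g)$ fixed, we have $\eta^2e^{\sigma t}=o(\rho)$ and $\eta^{4/5}t\to0$ on the interval considered. Also $|b_-(0)|^2+|\F(0)|=O_{U,g}(\eta^2)$. So \eqref{h2} returns \eqref{boot} with constants independent of $C_1$ and $C_2$, provided that $\kappa_0$, $\sigma$ and $\eta$ are small. This proves the claim. Decreasing $\eta_*(U,g)$, we obtain for $\rho\le\kappa_0\sigma^2$
\begin{equation}\label{linear}
R\lesssim\rho+\sigma^3,\qquad|b_+(t)-b_+(0)e^{-ict}|\lesssim\sigma^{-2}\rho^2+\sigma\rho,\qquad|\F|\lesssim\sigma^6 .
\end{equation}

Let $t_0$ be the time at which $\rho=\kappa_0\sigma^2$. Then $R(t_0)\gtrsim|b_+(t_0)|\ge\rho/2$, and \eqref{h2} gives $|a(t_0)|\gtrsim\sigma^2$. This is the lower bound. The upper bound is \eqref{linear} before $t_0$, and \eqref{upper} with $D\approx\sigma^5$ after $t_0$. We define $t_\eta$ and $x_\eta$ by
\begin{equation}\label{shift}
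b_+(0)e^{-ict_\eta+ix_\eta}=-\pi\bar\sC\,\frac{K(0)\chi(0)}{U'(0)^2}\,\sigma^2 .
\end{equation}
Since $|t_\eta-t_0|\lesssim1/\sigma$, the assertion follows.
\end{proof}

Before proving part (b), we rewrite \eqref{model}. The transport equation is equivalent to
\begin{equation}\label{Zeq}
\partial_\tau Z+Y\partial_xZ+\partial_YF=-\partial_\tau\Phi,\qquad F=\Phi_xZ .
\end{equation}
Consider a weak solution with $|\sa|+\|Z\|=O(e^\tau)$, and let $\hat f(\xi)=\int fe^{-iY\xi}dY$. Then $(\partial_\tau-\partial_\xi)\hat Z_1=-i\xi\hat F_1-2\pi\dot\sa\,\delta_{\xi=0}$. Integrating along characteristics gives
\[
\hat Z_1(\tau,\xi)=G(\tau,\xi)-2\pi\dot\sa(\tau+\xi)\mathbf 1_{\xi<0},
\]
where
\[
G(\tau,\xi)=-i\int_{-\infty}^\tau(\xi+\tau-s)\hat F_1(s,\xi+\tau-s)\,ds .
\]
In particular $\dot\sa\in L^2_{\rm loc}$. We define the principal value in \eqref{model} as the mean of the two one-sided limits of $\hat Z_1$ at $\xi=0$, namely $G(\tau,0)-\pi\dot\sa$. The last equation of \eqref{model} then becomes
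\begin{equation}\label{volterra}
i\pi\bar\sC\,(\dot\sa+i\sC\sa)=G(\tau,0).
\end{equation}
Next put
\[
J=\int\frac{Z_1\,dY}{Y-\sC}=i\int_0^\infty e^{i\sC\xi}G(\tau,\xi)\,d\xi .
\]
Then $J=O(e^{2\tau})$ and $\dot J+i\sC J=-iG(\tau,0)-\int F_1(Y-\sC)^{-2}dY$. So \eqref{volterra} is equivalent to
\begin{equation}\label{bmodel}
\dot\sB+i\sC\sB=-\int\frac{F_1\,dY}{(Y-\sC)^2},\qquad\sB:=-\pi\bar\sC\,\sa+J .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
\textbf{Step 1: uniqueness.} Let $(\sa,Z)$ and $(\sa',Z')$ be two solutions. Put $\alpha=\sa-\sa'$ and
\[
m(\tau)=\sup_{s\le\tau}|\alpha(s)|+\|\dot\alpha\|_{L^2(-\infty,\tau)} .
\]
By \eqref{volterra}, $m=O(e^\tau)$. We work on a half-line $\tau\le\tau_1$, and constants may depend on $\tau_1$ and on the two solutions. Write $Z-Z'=z+z'$, where
\[
z(\tau,x,Y)=-\int_{-\infty}^\tau\partial_\tau(\Phi-\Phi')\big(s,x-Y(\tau-s)\big)\,ds .
\]
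Plancherel's theorem gives $\|z\|\lesssim m$. The remainder solves
\[
(\partial_\tau+Y\partial_x+\Phi_x\partial_Y)z'=-\partial_Y\big(\Phi_xz+(\Phi-\Phi')_xZ'\big).
\]
The flow of $(Y,\Phi_x)$ from time $s$ to time $\tau$ preserves area and has Lipschitz constant $O(\langle\tau-s\rangle)$. By duality,
\[
\|z'(\tau)\|_{H^{-1}}\lesssim\int_{-\infty}^\tau\langle\tau-s\rangle e^sm(s)\,ds\lesssim m(\tau).
\]
Hence $\|F-F'\|_{H^{-1}}\lesssim e^\tau m$. By \eqref{volterra} and the inequalities of Minkowski and Plancherel, $f=\dot\alpha+i\sC\alpha$ satisfies
\begin{equation}\label{uniq}
\|f\|_{L^2(-\infty,\tau)}\lesssim\int_{-\infty}^\tau\langle\tau-s\rangle^2e^sm(s)\,ds .
\end{equation}
Since $e^{i\sC\tau}\alpha\to0$ at $-\infty$, we have $\alpha(\tau)=\int_{-\infty}^\tau e^{-i\sC(\tau-s)}f\,ds$. Thus a bound $m\le Me^\tau$ on $(-\infty,\tau_0]$ improves itself to $m\lesssim Me^{2\tau}$. This forces $m=0$ when $\tau_0$ is very negative. Gronwall's inequality and \eqref{uniq} give $m=0$ at later times.

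\textbf{Step 2: convergence.} Let $\sa^U$ and $\sW^U$ be the rescaled quantities in the theorem. In the same variables, put
\[
Z^U=\frac{U'(0)}{K(0)\sigma^2}\zeta,\qquad\sB_\pm^U=\frac{U'(0)^2e^{ix_\eta}}{K(0)\chi(0)\sigma^2}b_\pm,\qquad\Phi^U=2\RE(\sa^Ue^{ix}).
\]
On every bounded $\tau$ interval, \eqref{linear} and \eqref{upper} give
\begin{equation}\label{unif}
|\sa^U|+\|Z^U\|\lesssim\min(1,e^\tau)+o(1),\qquad\F=o(\sigma^5).
\end{equation}
Since $\|\psi^\perp\|_{H^2}\lesssim\sigma^{5/2}$, we have in $L^2_{\rm loc}$
\[
\sW^U=-\tfrac12Y^2+\Phi^U+Z^U+o(1),
\]
and $\sW^U$ is transported by a divergence free field $(Y,\Phi^U_x)+o(1)$. So $\sW^U$ is weakly equicontinuous in $\tau$. The average of $\sW_1^U$ over $|Y|\le M$, with a smooth weight, equals $\sa^U+O(M^{-1/2})+o(1)$. Therefore $\sa^U$ is asymptotically equicontinuous.

Along a subsequence, $\sa^U\to\sa$ locally uniformly and $Z^U\rightharpoonup Z$ for each $\tau$. The limit solves \eqref{Zeq} and is $O(\min(1,e^\tau))$.

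The function $\theta_+$, rescaled in $y$ and suitably normalized, converges together with its derivative in $L^2$ to $(Y-\sC)^{-1}$. Also $\pi I/\IM I\to-\pi\bar\sC$. So \eqref{brep}, whose proof only requires $R\lesssim\sigma^2$, gives $\sB^U_+\to\sB$. The estimates leading to \eqref{rem} show that
\[
\mathcal R=\int(\psi^\parallel_x\zeta)_1\,\theta_+'\,dy+o(\sigma^3).
\]
Hence \eqref{bdot} converges to \eqref{bmodel}. Finally, \eqref{linear} and \eqref{shift} give $e^{i\sC\tau}\sB\to-\pi\bar\sC$ as $\tau\to-\infty$. Since $J=O(e^{2\tau})$, this means that $e^{i\sC\tau}\sa\to1$. The limit is therefore the solution of Step 1, and the whole family converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(c)]
Boundedness follows from \eqref{unif}. Suppose that $\sa\to0$ as $\tau\to\infty$. By \eqref{unif} and \eqref{coer}, Lemma \ref{hyp} applies at large $\tau$. Passing to the limit in it, we obtain functions $\sB_\pm$ such that, for large $\tau$,
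\[
|\sa|+\|Z\|\approx|(\sB_+,\sB_-)|,\qquad|\dot\sB_\pm+i\sC_\pm\sB_\pm|\le\tfrac14|(\sB_+,\sB_-)|,
\]
where $\sC_\pm=\nu\pm i$. The bounded function $q=|\sB_+|^2-|\sB_-|^2$ satisfies $\dot q\ge|q|$, so $q\le0$. It follows that $\sB_-$, and with it $\sa$ and $Z$, decays like $e^{-\tau/2}$.

The trajectories $(x,Y)(\tau)$ solve $\ddot x=\Phi_x$ with $Y=\dot x$, and $\Phi$ now decays exponentially at both ends. Label them by their incoming data: $x(\tau)=x_-+\tau Y_-+o(1)$ as $\tau\to-\infty$. Let $Y_+=Y(+\infty)$. By the Riemann--Lebesgue argument, $\sup_\tau|Y(\tau)-Y_-|\to0$ as $|Y_-|\to\infty$. The function $\sW$ is transported and tends to $-Y^2/2$ at both ends. Hence $Y_+^2=Y_-^2$, and by continuity $Y_+=Y_-$.

Consider $\xi=\partial x/\partial x_-$. It solves $\ddot\xi=\Phi_{xx}\xi$ and tends to $1$ at $-\infty$. Since $Y_+=Y_-$, we have $\dot\xi\to0$ at $+\infty$, so $\xi$ has a nonzero limit there. The number of zeros of $\xi$ is therefore locally constant in $(x_-,Y_-)$. It vanishes for large $|Y_-|$, where $\xi\to1$ uniformly by the same oscillation argument. So $\xi>0$ on every trajectory, and
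\[
\int_{\mathbb R}\Phi_{xx}(\tau,x(\tau))\,d\tau=\int_{\mathbb R}(\dot\xi/\xi)^2\,d\tau .
\]
Integrate this identity over the trajectories with $|Y_-|\le M$. At each time they fill the strip $|Y|\le M$ up to a set of area $o(1)$ as $M\to\infty$. The integral of $\Phi_{xx}$ over the strip is zero. Thus the left side tends to $0$. We conclude that $\dot\xi\equiv0$, and hence $\sa\equiv0$, a contradiction.
\end{proof}

\subsection{Odd profiles}
In this subsection $U$ is odd and $\delta>0$. Then $I$ is purely imaginary, and Lemma \ref{mode} gives
\begin{equation}\label{gain}
2\pi\delta|a|^2=(1+o(1))\frac{K(0)}{2U'(0)^3}\,\pi^2\sigma\varpi^4 .
\end{equation}
Define
\[
P(\varpi)=\frac{K(0)}{2U'(0)^3}\,\varpi^4\big(\Theta\varpi-\pi^2\sigma\big).
\]

\begin{lemma}\label{landau}
If $\N\lesssim\sigma^5$ and $\|w^*-(U')^*\|=o(\sigma^{5/2})$, then $\F\ge P(\varpi)-o(\sigma^5)$. Conversely, for each $\varpi_0\approx\sigma$ there is a rearrangement of $U'$ with $\|\omega\|\lesssim\sigma^2$ and $\F\le P(\varpi_0)+o(\sigma^5)$.
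\end{lemma}

\begin{proof}
Let $w^\parallel=U'+K\psi^\parallel$ and $\alpha=\varpi^2/U'(0)$. Translate $x$ so that $a\ge0$. In the variable $Y=U'(0)y/\varpi$ we have, to leading order,
\[
w^\parallel-w_m=K(0)\alpha\big(\cos x-Y^2/2\big),\qquad U'-w_m=-K(0)\alpha Y^2/2 .
\]
The rearrangement of $-Y^2/2$ is $-m^2/32\pi^2$. So the squared distance between the rearrangements of these two model functions is $K(0)^2\Theta\varpi^5/U'(0)^3$.

Let $T$ be truncation to the interval $[w_m-M\sigma^2,w_m+M\sigma^2]$. We claim that
\[
\|T(w)-T(w^\parallel)\|\le\|\zin\|+C\sqrt\ell\,\sigma^{5/2}+o(\sigma^{5/2}).
\]
The set where $|\zeta|\ge\ell^2/C$ has area $O_\ell(\sigma^5)$ and contributes $o(\sigma^{5/2})$. Off this set, the two truncations agree for $|y|\ge\ell$. For $|y|\le\ell$ they differ by at most $|\zin|+K|\psi^\perp|$, and $\|\psi^\perp\|_\infty\lesssim\sigma^{5/2}$. This proves the claim. Rearrangement commutes with $T$ and does not increase $L^2$ distances. So the left side of the claim is at least
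\[
\|T((U')^*)-T((w^\parallel)^*)\|-o(\sigma^{5/2}).
\]
Insert this in \eqref{sharp} and use \eqref{gain}. Letting $\sigma\to0$, then $M\to\infty$ and $\ell\to0$, proves the first assertion.

For the converse, let $p=2a_0\chi\cos x$ with $2U'(0)\chi(0)a_0=\varpi_0^2$. Let $w$ be the rearrangement of $U'$ that is ordered like $\Psi+p$, and put $z=\omega-Kp$. We have $\frac12\|\nabla\psi\|^2\ge\int\omega p-\frac12\|\nabla p\|^2$. So \eqref{taylor} gives
\begin{equation}\label{trial}
\F\le\int B(y,z)-2\pi\delta a_0^2+O\big(a_0^{11/4}+a_0\|z\|^{3/2}\big).
\end{equation}
Let $\mathsf g=h^{-1}$, so that $U'=\mathsf g(\Psi)$. By Lemma \ref{casimir}(ii), $\|\mathsf g(\Psi+p)-U'-Kp\|\lesssim a_0^{7/4}$. At points where $\Psi+p=(\Psi+p)^*(m)$, we have
\[
w-\mathsf g(\Psi+p)=\mathsf g(\Psi^*(m))-\mathsf g((\Psi+p)^*(m)).
\]
This is $O(\min(a_0,a_0^2/m^2))$. Indeed, for $|y_0|\gg a_0^{1/2}$, the level curve $\Psi+p=\Psi(y_0)$ near $y=y_0$ is the graph
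\[
y=y_0+p(x,y_0)/U(y_0)+O(a_0^2/|y_0|^3),
\]
and the first order term has zero mean in $x$. The same bound shows that $\Theta$ is finite. By dominated convergence in the rescaled variable, $z$ concentrates at $|y|=O(\sigma)$ and
\[
\int B(y,z)=\frac{K(0)}{2U'(0)^3}\Theta\varpi_0^5+o(\sigma^5).
\]
Now use \eqref{trial} and \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) For all times, $\N\lesssim\sigma^5$ by \eqref{upper}. Also $\F\lesssim\sigma^6$ and $\|w^*-(U')^*\|\le\sigma^3$. Lemma \ref{landau} gives $P(\varpi)\le o(\sigma^5)$.

(b) Take the set of data with $\|\omega\|<\sigma^3$ and $\F<0$. If $\psi=\eta\chi\cos x$, then $\zeta=-\delta\psi$ and
\[
\F=\frac{\delta^2}2\int\frac{\psi^2}K-\frac\delta2\|\psi\|^2+o(\eta^2)<0 .
\]
The quadratic part of $\F$ stays negative in nearby directions, which gives the open set of $g$. For data in our set, Theorem \ref{T1} and \eqref{coer} show that for all $t$
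\[
|a|\lesssim\sigma^2,\qquad\sigma|a|^2\gtrsim|\F|,\qquad R\lesssim|a| .
\]
This proves the bound on the infimum and the upper bound on the $\limsup$. Suppose that $|a|\le\kappa\sigma^2$ for all large $t$, with $\kappa$ small. Then Lemma \ref{hyp} gives $R\approx|b|$ and
\[
\frac d{dt}\big(|b_+|^2-|b_-|^2\big)\ge2\sigma|b|^2-C|b|^3/\sigma\ge\sigma|b|^2\gtrsim|\F|>0 .
\]
This contradicts the boundedness of $b$.

(c) Let $\mathcal S$ be the set of rearrangements of $U'$, and let $\mathcal C$ be its closed convex hull in $L^2$. On $\mathcal C$ we have $w\le w_m$ and $\int\omega=0$. Since $h$ is increasing, Jensen's inequality gives $\F\le-E$ on $\mathcal C$, with equality on $\mathcal S$. The energy $E$ is weakly continuous. Let $\mathcal M$ be the set of its maximizers on the intersection of $\mathcal C$ with a small fixed closed ball $\|\omega\|\le\eta_1$, on which $N\le N_0$.

Let $w\in\mathcal M$. Then $\F\le-E\le0$. By Lemma \ref{trap}, $\N\lesssim\sigma^5$, so $w$ is interior to the ball. By the Hardy--Littlewood inequality, some $\tilde w\in\mathcal S$ maximizes $\int\tilde w(\Psi+\psi)$ over $\mathcal C$. Then
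\[
E(w+s(\tilde w-w))\ge E(w)+\tfrac12s^2\|\nabla(\tilde\psi-\psi)\|^2\qquad(0\le s\le1),
\]
so $w=\tilde w\in\mathcal S$. Varying $w$ by smooth area preserving flows shows that it is a steady solution. Lemma \ref{landau} gives $P(\varpi)\le\min P+o(\sigma^5)$. The minimum of $P$ is attained only at $4\pi^2\sigma/5\Theta$, which gives the value of $\varpi$.

Finally, let $w_n$ be solutions with $\operatorname{dist}(w_n(0),\mathcal M)\to0$, and let $t_n$ be arbitrary. By \eqref{upper}, $w_n(t_n)$ lies in the ball. Its distance to $\mathcal S$ tends to $0$, and its energy tends to the maximum. So every weak limit point belongs to $\mathcal M\subset\mathcal S$. The $L^2$ norms converge, and hence the convergence is strong. This proves stability.
\end{proof}

\appendix
\section{The unstable solution of the Rayleigh equation}\label{appA}

For $f\in C^1$ and small $c$ with $\IM c\approx|c|$, the Plemelj formula gives
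\begin{equation}\label{plemelj}
\int_{-1}^1\frac{f\,dy}{U-c}=\mathrm{p.v.}\!\int_{-1}^1\frac fU\,dy+\frac{i\pi f(0)}{U'(0)}+O\big(|c|^{1/2}\|f\|_{C^1}\big).
\end{equation}
Let
\[
I=\mathrm{p.v.}\!\int_{-1}^1\frac{K\chi^2}U\,dy+\frac{i\pi K(0)\chi(0)^2}{U'(0)} .
\]
The number $\nu$ is the value of $-\RE I/\IM I$ at $U_*$.

\begin{lemma}\label{mode}
For small $\delta>0$ there are $c=-\delta/I+O(\delta^{3/2})$ and $\phi\in H^2\cap H_0^1$, with $\|\phi-\chi\|_{H^2}\lesssim\delta^{1/2}$, such that
\[
(\mathcal H+1)\phi=\frac{cK}{U-c}\,\phi .
\]
This is the Rayleigh equation $(U-c)(\phi''-\phi)=U''\phi$.
\end{lemma}

\begin{proof}
Let $|c+\delta/I|\le\delta^{5/4}$. Multiplication by $cK/(U-c)$ has norm $O(\delta^{1/2})$ from $H^2$ to $L^2$. The operator $\mathcal H+1$ is invertible on the orthogonal complement of $\chi$. A Neumann series therefore solves the projection of the equation onto that complement. It gives $\phi=\chi+O(\delta^{1/2})$ with $\langle\phi,\chi\rangle=1$, depending continuously on $c$. The remaining equation is
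\[
c=-\delta\Big/\int\frac{K\chi\phi}{U-c}\,dy .
\]
By \eqref{plemelj}, the integral equals $I+O(\delta^{1/2})$. Brouwer's theorem gives a solution.
\end{proof}

\section{Regularity of the Casimir}\label{appB}

\begin{lemma}\label{casimir}
There is a function $h(y,s)$ with $h(y,U'(y))=\Psi(y)$ that has the following properties on bounded ranges of $s$. Put $z=s-U'(y)$ and $r=(w_m-s)_+$.
\begin{enumerate}[(i)]
\item $(h(y,s)-\Psi(y))/z\gtrsim1$.
\item $|\partial_sh-1/K(y)|\lesssim\min(|z|^{1/2},|z|/|y|)$.
\item $|\partial_yh|\lesssim r$, and $\partial_yh$ is supported where $|z|\approx r\gtrsim y^2$.
\end{enumerate}
If $U$ is odd, then $h$ is independent of $y$ and increasing in $s$.
\end{lemma}

\begin{proof}
By (A2), $U'$ is strictly monotone on each side of $0$, and $w_m-U'(y)\approx y^2$. Define $h_\pm(U'(y))=\Psi(y)$ for $\pm y\ge0$, and extend $h_\pm$ affinely in a $C^1$ way. Then $h_\pm'(U'(y))=1/K(y)$. So $h'_\pm$ is a positive Lipschitz function of $\sqrt r$, and $h_+'(w_m)=h_-'(w_m)$. In particular $|h_+-h_-|\lesssim r^{3/2}$. If $U$ is odd, then $h_+=h_-$.

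Choose $\kappa$ so small that $|y|\le\kappa\sqrt r$ implies $w_m-U'(y)\le r/2$ and $|\Psi(y)|\le\frac12|h_\pm(s)|$. Let $0\le\vartheta\le1$ be smooth, equal to $0$ on $(-\infty,-\kappa]$ and to $1$ on $[\kappa,\infty)$. Set
\[
h=\vartheta(y/\sqrt r)\,h_++\big(1-\vartheta(y/\sqrt r)\big)h_- ,
\]
with $h=h_+=h_-$ when $r=0$.

Where $|y|\ge\kappa\sqrt r$, we have $h=h_{\operatorname{sgn}y}$, and all assertions follow from the properties of $h_\pm$. The graph $s=U'(y)$ lies in this region. In the remaining region $-z\approx r\approx\Psi-h$, and differentiation gives $\partial_sh=1/K(y)+O(\sqrt r)$ and $\partial_yh=O(r)$. This proves (i)--(iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Arn} V. I. Arnold, \emph{An a priori estimate in the theory of hydrodynamic stability}, Izv. Vyssh. Uchebn. Zaved. Mat. 54 (1966).
\bibitem{BMT} N. J. Balmforth, P. J. Morrison and J.-L. Thiffeault, \emph{Pattern formation in Hamiltonian systems with continuous spectra; a normal-form single-wave model}, preprint (2013).
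\bibitem{BGS} C. Bardos, Y. Guo and W. Strauss, \emph{Stable and unstable ideal plane flows}, Chinese Ann. Math. Ser. B 23 (2002).
\bibitem{BP} M. Bialy and L. Polterovich, \emph{Hopf-type rigidity for Newton equations}, Math. Res. Lett. 2 (1995).
\bibitem{Bur} G. R. Burton, \emph{Global nonlinear stability for steady ideal fluid flow in bounded planar domains}, Arch. Ration. Mech. Anal. 176 (2005).
\bibitem{CS} S. M. Churilov and I. G. Shukhman, \emph{The nonlinear development of disturbances in a zonal shear flow}, Geophys. Astrophys. Fluid Dyn. 38 (1987).
\bibitem{Cra} J. D. Crawford, \emph{Universal trapping scaling on the unstable manifold for a collisionless electrostatic mode}, Phys. Rev. Lett. 73 (1994).
\bibitem{DD} M. Dolce and T. D. Drivas, \emph{On maximally mixed equilibria of two-dimensional perfect fluids}, Arch. Ration. Mech. Anal. 246 (2022).
\bibitem{GL} M. E. Goldstein and S. J. Leib, \emph{Nonlinear roll-up of externally excited free shear layers}, J. Fluid Mech. 191 (1988).
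\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GuL} D. Guo and X. Luo, \emph{Inviscid damping without derivatives near Couette flow}, arXiv:2608.24840.
\bibitem{IJ} A. D. Ionescu and H. Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023).
\bibitem{Lin03} Z. Lin, \emph{Instability of some ideal plane flows}, SIAM J. Math. Anal. 35 (2003).
\bibitem{Lin04} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004).
\bibitem{LZ} Z. Lin and C. Zeng, \emph{Inviscid dynamical structures near Couette flow}, Arch. Ration. Mech. Anal. 200 (2011).
\bibitem{MZ} N. Masmoudi and W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024).
\bibitem{OY} S. Ogawa and Y. Y. Yamaguchi, \emph{Landau-like theory for universality of critical exponents in quasistationary states of isolated mean-field systems}, Phys. Rev. E 91 (2015).
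\bibitem{OWM} T. M. O'Neil, J. H. Winfrey and J. H. Malmberg, \emph{Nonlinear interaction of a small cold beam and a plasma}, Phys. Fluids 14 (1971).
\bibitem{She} T. G. Shepherd, \emph{Rigorous bounds on the nonlinear saturation of instabilities to parallel shear flows}, J. Fluid Mech. 196 (1988).
\bibitem{SR} A. Simon and M. N. Rosenbluth, \emph{Single-mode saturation of the bump-on-tail instability: immobile ions}, Phys. Fluids 19 (1976).
\bibitem{SZ} D. Sinambela and W. Zhao, \emph{The transition to instability for stable shear flows in inviscid fluids}, arXiv preprint (2023).
\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping for a class of monotone shear flow in Sobolev spaces}, Comm. Pure Appl. Math. 71 (2018).
\end{thebibliography}
\end{document}
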